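\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ho}{\widehat{\omega}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\osc}{osc}

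\begin{document}
\title{A numerical criterion for scalar-flat K\"ahler ALE surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine which K\"ahler classes on an arbitrary ALE K\"ahler surface contain a scalar-flat K\"ahler ALE metric. The answer is a positivity condition involving only the intersection matrix of the compact curves and their areas. The surface need not be minimal, a resolution of $\CC^2/\Gamma$, or symmetric. It follows that every ALE K\"ahler surface carries a scalar-flat K\"ahler ALE metric, and that all of its K\"ahler classes contain one exactly when the negative part of the anticanonical class has no coefficient greater than one.
\end{abstract}
\maketitle

\section{Introduction}

We first fix the class of spaces under discussion. A tensor defined near infinity in $\CC^2/\Gamma$ belongs to $C^\infty_\gamma$ if its derivatives of each order $j$ are $O(|z|^{\gamma-j})$.

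\begin{definition}
A complete connected K\"ahler surface $(X,\omega)$ is \emph{ALE} if the complement of a compact set is diffeomorphic to $\{|z|>R_0\}/\Gamma$, where $\Gamma\subset\mathrm{U}(2)$ is finite and acts freely on $S^3$, in such a way that the metric and the complex structure differ from the Euclidean ones by elements of $C^\infty_{-\tau}$ for some $\tau\in(1,2)$. A \emph{K\"ahler class} is the cohomology class of such a form $\omega$.
\end{definition}

The restriction on $\tau$ excludes no scalar-flat example, see \cite[Section 2.2]{HV2}. By Hein-R\u{a}sdeaconu-\c{S}uvaina \cite{HRS}, $X$ is a resolution of a deformation of $\CC^2/\Gamma$. The question is which of its K\"ahler classes contain a scalar-flat metric. The closest earlier results are the following.
\begin{itemize}
\item There are explicit constructions by Kronheimer \cite{Kro} for $\Gamma\subset\mathrm{SU}(2)$, by LeBrun \cite{LeB} on $\mathcal{O}(-n)$, and by Calderbank-Singer \cite{CS} for cyclic $\Gamma$.
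\item Lock-Viaclovsky \cite{LV} proved that the minimal resolution of every $\CC^2/\Gamma$ has scalar-flat K\"ahler ALE metrics with a circle action. In the non-cyclic case these come from gluing, and all curves but one have small area.
\item Han-Viaclovsky showed that existence persists under small deformations \cite{HV1}. In \cite{HV2} they found a scalar-flat class on each minimal surface which has cyclic group or lies over the Artin component. They treated all classes in several families, and conjectured that on a minimal surface every class is scalar-flat.
\item Yao \cite{Yao} proved that a class contains at most one scalar-flat K\"ahler metric with given Euclidean asymptotics.
\end{itemize}

To state the main result, let $E_1,\dots,E_k$ be the compact curves in $X$. Write $E=\sum E_i$, $K=K_X$ and $L=[\omega]$. Call a real divisor $N=\sum n_iE_i$ \emph{admissible} if
\begin{align*}
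n_i\ge0\quad\text{and}\quad (L-N)\cdot E_i\ge0\qquad\text{for all } i.
\end{align*}
Let $B_N$ be the sum of the curves $E_i$ with $n_i>0$, and put
\begin{align}\label{G}
G(N)=B_N\cdot(L-N)-K\cdot N.
\end{align}

\begin{definition}
A \emph{path} is a family $N(s)$, $0\le s\le1$, of admissible divisors with $N(0)=0$ whose coefficients are convex functions of $s$. The class $L$ is \emph{stable} if
\begin{align*}
\cA(N):=\int_0^1G(N(s))\,ds>0
\end{align*}
for every path which does not vanish identically on $[0,1)$.
\end{definition}

The $E_i$ are smooth rational curves, so $K\cdot E_i=-2-E_i^2$. Stability is therefore a property of the matrix $(E_i\cdot E_j)$ and the areas $L\cdot E_i$. Our main theorem says that this property decides the existence problem on every ALE K\"ahler surface.

\begin{theorem}\label{t1}
Let $(X,\omega)$ be any ALE K\"ahler surface, and $L=[\omega]$. The following are equivalent.
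\begin{enumerate}
\item There is $\vp\in C^\infty_{2-\tau}$ such that $\omega+dd^c\vp$ is a scalar-flat K\"ahler form.
\item $X$ has a scalar-flat K\"ahler ALE metric in which each $E_i$ has area $L\cdot E_i$.
\item $L$ is stable.
\end{enumerate}
If a compact group acts by holomorphic isometries of $\omega$, linearly in the chart at infinity, then $\vp$ can be chosen invariant.
\end{theorem}

Thus, once the configuration of curves and their areas are given, existence does not depend on the group at infinity, on the moduli of the complex structure, or on the remaining periods of $\omega$. Together with \cite{HRS} and \cite{Yao}, this classifies scalar-flat K\"ahler ALE surfaces.

The proof is completed in Section \ref{exist}, and runs as follows. A path gives a degeneration of the metric along $E$ on which the K-energy has slope $2\cA$. In Section \ref{energy} we use this to prove that stability is necessary, and that it controls the K-energy of potentials which degenerate only along $E$. For sufficiency we follow Chen's continuity path \cite{Chen}, and the main task is to bound the entropy. In Section \ref{apriori} we split the volume form of a solution into three parts. The part closest to $E$ is controlled by stability, and the next by the fact that quotient singularities are log terminal. The last part may spread over arbitrarily large scales. It is controlled by convexity of a twisted K-energy, based at a metric whose asymptotic cone is slightly narrower than $\CC^2/\Gamma$.

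Several ideas are borrowed. The integral $\cA$ is a relative of the invariants of Donaldson \cite{Don} and Ross-Thomas \cite{RT}. Extracting a destabilizing ray and computing its slope from a Legendre transform follows \cite{BBJ,Li,RWN,Xia}. The a priori estimates adapt those of Chen-Cheng \cite{CC}, with barriers as in Di Nezza-Lu \cite{DL}. The relative entropy, its control of the complex Hessian, and compactly supported geodesics are used on ALE manifolds in \cite{Yao}.

\subsection{The cone of scalar-flat classes}
Let $D=\sum\gamma_iE_i$ be the least effective real divisor with $(K+D)\cdot E_i\le0$ for all $i$. This is the negative part of the Zariski decomposition of $-K$ along $E$.

\begin{theorem}\label{t2}
Let $X$ be any ALE K\"ahler surface.
\begin{enumerate}
\item Some K\"ahler class on $X$ contains a scalar-flat K\"ahler ALE metric.
\item Every K\"ahler class on $X$ contains one if and only if $\gamma_i\le1$ for all $i$.
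\end{enumerate}
\end{theorem}

Minimal surfaces have $\gamma_i<1$. So the conjecture of \cite{HV2} is a special case, and the theorem of \cite{LV}, including the circle action, holds in every K\"ahler class.

\subsection{Explicit inequalities}
We do not know whether stability always reduces to finitely many inequalities. It does so for star-shaped configurations.

\begin{proposition}\label{star}
Suppose that $E$ is connected and that no curve other than $E_1$ meets more than two of the others. Let $N_t$ be the least admissible divisor with $n_1=t$. Then $L$ is stable if and only if the piecewise quadratic function $\int_0^TG(N_t)\,dt$ is positive for all $T>0$.
\end{proposition}

\begin{example}\label{ex}
Blow up the origin of $\CC^2$, then $m$ distinct points of the exceptional curve, and then one point on each of the $m$ new curves, away from the first curve. Every K\"ahler class on this surface is scalar-flat if and only if $m\le4$. If the three generations of curves have areas $a$, $b$, $c$, then a scalar-flat metric exists if and only if
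\begin{align*}
a+2\sqrt{mc(b+c)}>mc,
\end{align*}
wherever the points are placed.
\end{example}

These consequences of Theorem \ref{t1} are proved in Section \ref{stable}.

\section{Building blocks}\label{blocks}

This section collects the functions and elementary estimates from which the proof is assembled. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $\tr\eta=2\eta\wedge\omega/\omega^2$, $\Delta=\tr dd^c$ and $|\nabla u|^2=\tr(du\wedge d^cu)$. A subscript $\vp$ on these operators refers to $\omega_\vp$. The Ricci form is $\rho=\Ric(\omega)=-dd^c\log\omega^2$, and $S(\omega)=\tr\rho$. Functions are integrated against $\omega^2$. The symbols $C$ and $\lesssim$ involve constants depending only on $(X,\omega)$ and on choices fixed once and for all. We put
\begin{align*}
h(t)=t\log t-t+1,\qquad\text{so that}\qquad ty\le h(t)+e^y-1\quad(t\ge0,\ y\in\RR).
\end{align*}
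We freely use the Sobolev inequality $\|u\|_{L^4}\lesssim\|\nabla u\|_{L^2}$, the bound $O(d^{-2})$ for the Green's function, and the Harnack inequality, which holds uniformly on all balls of $X$ \cite{GS}. For standard pluripotential theory we refer to \cite{Dem}.

\subsection{The underlying complex surface}\label{surface}
By \cite[Theorem A and Sections 2--3]{HRS}, $X$ is the complement of a divisor in a projective orbifold with $H^2(\mathcal O)=0$. A multiple of this divisor defines a birational morphism which is an isomorphism near infinity and maps $X$ onto a normal affine surface $Y$, contracting $E$. The surface $Y$ is the general fiber of a $\CC^*$-equivariant deformation of $\CC^2/\Gamma$, so it has only quotient singularities \cite{EV}. We need three consequences.
\begin{itemize}
\item $E$ is a negative definite normal crossing configuration of smooth rational curves. The numbers $d_i$ defined by $K\cdot E_j=\sum_id_iE_i\cdot E_j$ satisfy $d_i>-1$.
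\item The singularities of $Y$ are rational. Hence exact real $(1,1)$-forms on $X$ are $dd^c$-exact, and a closed real $(1,1)$-form with zero integral over each $E_i$ is $dd^c$-exact near $E$. Also, nef line bundles are globally generated near $E$ \cite[Theorem 12.1]{Lip}. So near $E$ there are smooth closed forms $\vartheta_i\ge0$ with $\int_{E_j}\vartheta_i=\delta_{ij}$.
\item Resolving the points at infinity gives a smooth projective surface $\overline X\supset X$ with $h^{2,0}=0$. There is an exhaustion function $\zeta$ of $X$ such that $dd^c\zeta$ extends to a smooth semipositive form on $\overline X$ which is positive off $E$.
\end{itemize}

\begin{lemma}\label{extend}
Let $\eta\ge0$ be a smooth closed $(1,1)$-form on $X$. On any given compact set, $\eta$ agrees with a smooth closed semipositive form on $\overline X$, which is K\"ahler if $\eta$ is.
\end{lemma}

\begin{proof}
Since $S^3/\Gamma$ is a rational homology sphere, $H^2_c(X,\RR)\to H^2(X,\RR)$ is onto. Thus $\eta=\bar\eta+dd^cf$ for a closed $(1,1)$-form $\bar\eta$ on $\overline X$. Take $\bar\eta+dd^c(\xi f)+C\,dd^c\gamma(\zeta)$. Here $\gamma$ is convex, zero up to a large value $t_0$ and of slope one after $t_0+1$, the cutoff $\xi$ equals one on $\{\zeta\le t_0+1\}$, and $C$ is large.
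\end{proof}

Let $\sigma_i$ be the defining section of $E_i$. Choose Hermitian metrics such that $x_i=\log|\sigma_i|^2$ is nonpositive and compactly supported, and write $dd^cx_i=[E_i]-\theta_i$.

\subsection{Barriers}
For large $C$, the function $\log|z|^2+C|z|^{-\tau}$ is plurisubharmonic (psh) near infinity. Taking a regularized maximum with a constant, we get a smooth function $r\ge1$, constant near $E$, such that $\log r$ is psh, $r=\mathrm{const}\cdot|z|(1+O(|z|^{-\tau}))$, and $\omega-dd^cr^2\in C^\infty_{-\tau}$. Note that
\begin{align*}
dd^c(\log r^2+r^{-1/2})\ge\tfrac1{16}r^{-5/2}dd^cr^2.
\end{align*}
Adding a small multiple of a cutoff of $\zeta$ to $\log r^2+r^{-1/2}$ gives a psh function $\psi^\circ$ which is strictly psh off $E$. By negative definiteness, $-\sum b_iE_i$ is ample near $E$ for suitable small $b_i>0$. So for some $f\in C_c^\infty(X)$, the function $\psi=\psi^\circ+\sum b_ix_i+f$ satisfies
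\begin{align}\label{psi}
dd^c\psi=\beta+\sum b_i[E_i],\qquad r^{-5/2}\omega\lesssim\beta\lesssim r^{-2}\omega,
\end{align}
with $\beta$ smooth. In particular $\omega\lesssim\beta+dd^cr^2$, and there is a constant $A$ with $\pm\rho\le A\beta$.

Fix a smooth concave $\chi$ with $\chi(t)=t$ for $t\le-1$ and $\chi(t)=0$ for $t\ge1$. For $a\ge1$ put $\psi_a=\chi(\psi-\log a)$. This function is nonpositive and compactly supported. Where $\psi\ge\log a-1$ we have $|\beta|+|\nabla\psi|^2\lesssim1/a$, and therefore
\begin{align}\label{psia}
dd^c\psi_a\ge\beta-Ca^{-1}\omega .
\end{align}

\begin{lemma}\label{models}
Let $N=\sum n_iE_i$ range over a bounded set of real divisors with $(L-N)\cdot E_i\ge0$ for all $i$. There are a compact set $\cK$ and smooth functions $f_N\le0$ supported in $\cK$ such that $\omega-\sum n_i\theta_i+dd^cf_N\ge0$. One set $\cK$ serves for all forms $\omega_u$ with $u$ small in $C^2$.
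\end{lemma}

\begin{proof}
There are $f'_N\in C^\infty_c(X)$, affine in $N$, with $\omega-\sum n_i\theta_i+dd^cf'_N=\sum((L-N)\cdot E_i)\vartheta_i$ near $E$. Take $f_N=f'_N+C\chi(\psi^\circ-\log a)$, choosing first $C$ and then $a$ large. For $\omega_u$, also subtract a fixed cutoff of $u$ from $f_N'$.
\end{proof}

Taking convex combinations with $\omega$, we see that any $k$ positive numbers are the areas of the $E_i$ for some ALE K\"ahler form on $X$.

\subsection{The background metric}

\begin{lemma}\label{background}
After adding $dd^cf$ to $\omega$ for some $f\in C^\infty_{2-\tau}$, we may assume that $S(\omega)\in C^\infty_{-6}$ and $\int S(\omega)=0$. A symmetry group as in Theorem \ref{t1} can be preserved.
\end{lemma}

\begin{proof}
Let $\Delta_0$ be the Euclidean Laplacian. If $\gamma\le-2-\tau$ and $f\in C^\infty_{\gamma+4}$, then $S(\omega_f)-S(\omega)+\Delta_0^2f\in C^\infty_{\gamma-\tau}$. For nonintegral $\gamma$, the map $\Delta_0^2:C^\infty_{\gamma+4}\to C^\infty_\gamma$ is onto on an exterior domain. Cutting off the solution far away, so as to keep positivity, we can therefore improve the decay of $S$ repeatedly. After one step $S=O(r^{-2-2\tau})$ is integrable.

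At this stage add a cutoff of $m\log|z|$. The function $\Delta_0\log|z|$ is a nonzero multiple of $|z|^{-2}$. So $S$ changes by $O(r^{-4-\tau})$, while by Stokes' theorem the total scalar curvature changes by a nonzero multiple of $m$. Choose $m$ to make it vanish. The later corrections decay, and do not alter the total scalar curvature. Each step can be averaged over the group.
\end{proof}

\subsection{Mass estimates}
For a smooth closed $(1,1)$-form $T\ge0$, put $m_T(\ell)=\ell^{-2}\int_{r\le\ell}T\wedge\omega$.

\begin{lemma}\label{mass}
There is $\ell_0$ such that, for $\ell_0\le\ell\le\ell'$,
\begin{align}
m_T(\ell)&\lesssim\ell'^{-2}\int_{\ell'\le r\le2\ell'}T\wedge\omega,\label{m1}\\
m_T(\ell)\log(\ell'/\ell)&\lesssim\ell'^2+\sup_{\ell\le r\le\ell'}|f|\qquad\text{if }T=\omega_f\text{ and }\ell'\ge4\ell.\label{m2}
\end{align}
Moreover $\ell^{-2}\int_{B(p,\ell)}T\wedge\omega\lesssim\ell'^{-2}\int_{B(p,C\ell')}T\wedge\omega$ for all $p\in X$ and $0<\ell\le\ell'$.
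\end{lemma}

\begin{proof}
Let $x=\log r^2$ and, for large $t$, $n(t)=\int_{x=t}T\wedge d^cx$. By Stokes' theorem $n$ is increasing, $\int_{x<t}T\wedge dd^cr^2=e^tn(t)$, and $\int_{x<t}T\wedge\beta\le n(t)$. Hence $m_T(e^{t/2})\lesssim n(t)$. For $\xi\ge0$ compactly supported in $[\log\ell^2,\infty)$ this gives
\begin{align*}
m_T(\ell)\int\xi(t)\,dt\lesssim\int_X\xi(x)\,T\wedge dx\wedge d^cx,
\end{align*}
and \eqref{m1} follows. For \eqref{m2}, let $\xi$ be a cutoff function of $[\log\ell^2,\log\ell'^2]$ with transitions of unit length, and integrate by parts. The form
\begin{align*}
dd^c(\xi(x)\,dx\wedge d^cx)=-\xi'(x)\,dx\wedge d^cx\wedge dd^cx-\xi(x)(dd^cx)^2
\end{align*}
has bounded mass, because $(dd^cx)^2=O(r^{-4-\tau})$. The last assertion is Lelong's monotonicity formula at scales below a small multiple of $r(p)$, combined with \eqref{m1} at larger scales.
\end{proof}

\begin{lemma}\label{hessian}
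Let $\omega'$ and $\omega'+dd^cu$ be K\"ahler forms on $X$ with volume ratio $e^F$. Suppose that $(dd^cu)^2$ is integrable with integral zero. Then, with norms taken in $\omega'$ and an absolute constant,
\begin{align*}
\int\min\big(|dd^cu|,|dd^cu|^2\big)\,\omega'^2\lesssim\int h(e^F)\,\omega'^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\mu_1^2,\mu_2^2$, with $\mu_j>0$, be the eigenvalues of the second form relative to the first. We have $(\mu_1^2-1)(\mu_2^2-1)=(\mu_1\mu_2-1)^2-(\mu_1-\mu_2)^2$, so the two squares on the right have the same integral. The first is at most $h(e^F)$. Finally $|\mu_j-1|\le|\mu_1-\mu_2|+|\mu_1\mu_2-1|$.
\end{proof}

\subsection{The Monge-Amp\`ere equation}\label{MAsec}
We use the following case of \cite[Theorem 2.1]{CH}. Let $\omega'$ be an asymptotically conical K\"ahler form on $X$ with radius function $r'$, and let $0\le g\in C_c^\infty(X)$. Then there is a unique K\"ahler form $\omega'+dd^cw$ with square $(1+g)\omega'^2$ such that $w=O(r'^{-2+\ve})$, with the corresponding bounds on derivatives, for every $\ve>0$. By the maximum principle $w\le0$.

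\begin{lemma}\label{MA}
Take $\omega'=\omega$. If $g\le e^Q$ with $Q\ge1$, and $\int g\le V$, then $w\ge-CQ\sqrt V$.
\end{lemma}

\begin{proof}
We combine Hedberg's argument \cite{Hed} with an iteration of Ko\l odziej's type \cite{Kol}. The measure $\mu=\Delta w\,\omega^2$ is nonnegative by the arithmetic-geometric mean inequality. It has mass $\int g$, since $\int(dd^cw)^2=0$. Lemma \ref{mass} with $T=\omega_w$ and $\ell'=V^{1/4}$ gives
\begin{align*}
\mu(B(p,\ell))\lesssim\min\big(\ell^4\mu^*(p),\ \ell^2\sqrt V,\ V\big),
\end{align*}
where $\mu^*$ is the Hardy-Littlewood maximal function. If $\mu^*(p)\le e^t$ with $t\ge0$, then
\begin{align*}
|w(p)|\lesssim\int_0^\infty\mu(B(p,\ell))\ell^{-3}d\ell\lesssim(1+t)\sqrt V .
\end{align*}
The maximal inequality now yields
\begin{align}\label{expint}
\Vol\{w\le-C(1+t)\sqrt V\}\lesssim Ve^{-t}.
\end{align}

Let $V_j=4^{-j}V$ and $s_0=0$, and suppose that $\int_{w\le-s_j}g\le V_j$. Choose a smooth $g'$ with $0\le g'\le g$, $g'=g$ on $\{w\le-s_j\}$ and $\int g'\le2V_j$. The corresponding solution $w'$ satisfies $w'\le w+s_j$ by the comparison principle. Applying \eqref{expint} to $w'$ with $t=Q+C$ shows that we can take $s_{j+1}=s_j+CQ\sqrt{V_j}$. Thus $g=0$ on $\{w<-s_\infty\}$, where $s_\infty\lesssim Q\sqrt V$. This set is empty by the minimum principle.
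\end{proof}

\section{The K-energy near the compact curves}\label{energy}

In this section we relate stability to the K-energy of compactly supported potentials. For admissible $N$ write $P=L-N$. Put $c_i(N)=L\cdot E_i$ if $n_i>0$, and $c_i(N)=N\cdot E_i$ if $n_i=0$. Then \eqref{G} can be rewritten as
\begin{align}\label{G2}
G(N)=\sum_ic_i(N)-(K+E)\cdot N=B_N\cdot P+\sum_id_i(P-L)\cdot E_i .
\end{align}
The coefficients of a path are nondecreasing, and continuous on $[0,1)$.

\begin{lemma}\label{uniform}
If $L$ is stable, there is $\delta_0>0$ such that every path satisfies
\begin{align*}
\cA(N)\ge\delta_0\int_{\{N(s)\ne0\}}(1+L\cdot N(s))\,ds .
\end{align*}
\end{lemma}

\begin{proof}
On admissible divisors $G$ is locally bounded and lower semicontinuous, and $\liminf G(N)\ge\min_iL\cdot E_i$ as $N\to0$ with $N\ne0$. If $n_i=0$ then $P\cdot E_i\le L\cdot E_i$. So \eqref{G2} gives $G(N)\ge\sum(1+d_i)P\cdot E_i-C$. Since the intersection matrix is invertible, there is $\Lambda$ such that $G(N)\gtrsim1+L\cdot N$ when $L\cdot N\ge\Lambda$.

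Suppose that paths $N_j$ violate the inequality with $\delta_0=1/j$. Remove the initial interval on which $N_j=0$ and the final interval on which $L\cdot N_j>\Lambda$, and reparametrize affinely. We obtain uniformly bounded paths, nonzero for $s>0$, with $\limsup\cA(N_j)\le0$. A subsequence converges on $[0,1)$ to a path $N$. By Fatou's lemma, $\liminf\cA(N_j)$ is at least $\cA(N)>0$ if $N\not\equiv0$, and at least $\min_iL\cdot E_i$ if $N\equiv0$. Both are contradictions.
\end{proof}

\subsection{Convexity}
Here $\omega$ may be any K\"ahler form on $X$. For a bounded, compactly supported $\omega$-psh function $u$ and a smooth closed $(1,1)$-form $\eta$, set
\begin{gather*}
\cE^\eta(u)=\int u\,\eta\wedge(\omega+\omega_u)=2\int u\,\eta\wedge\omega-\int du\wedge d^cu\wedge\eta,\\
\cE(u)=\frac13\int u\,(\omega^2+\omega\wedge\omega_u+\omega_u^2),\qquad
\cE_i(u)=\int_{E_i}u\,(\omega+\omega_u).
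\end{gather*}
The entropy is $\cH(u)=\int h(\omega_u^2/\omega^2)$, taken to be $+\infty$ if $\omega_u^2$ has no density. The K-energy is $\cM=\cH-\cE^\rho$. By Lemma \ref{extend} we may regard $u$ as a potential on $\overline X$. There $\cM$ differs from Mabuchi's functional by a multiple of $\cE$, which is affine along geodesics.

\begin{lemma}\label{convex}
Let $\eta\ge0$ and $u\le0$. The geodesic $u_t$, $0\le t\le1$, from $0$ to $u$ on $\overline X$ satisfies $\max(u,-t\sup|u|)\le u_t\le0$, and $\cM+\cE^\eta$ is convex along it. If $u$ is smooth and $\omega_u>0$, then
\begin{align}\label{tangent}
\cM(u)+\cE^\eta(u)\ge\int v\,(S(\omega)-\tr\eta),
\end{align}
where $v=-\dot u_0$ vanishes wherever $u$ does, $0\le v\le\sup|u|$, and $\int v=-\cE(u)$.
\end{lemma}

\begin{proof}
The lower bound for $u_t$ is a subgeodesic with the correct endpoints. So $u_t$ is supported where $u$ is. On a compact manifold the K-energy twisted by a semipositive form is convex along finite energy geodesics \cite{BB}, \cite[Theorem 1.2]{BDL}. For smooth endpoints its derivative at $t=0$ is at least the value of the first variation formula on $\dot u_0$ \cite[Section 3]{BB}.
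\end{proof}

Suppose that $y-\sum e_ix_i$ is smooth, and write $dd^cy=\eta+\sum e_i[E_i]$. Let $u,u'$ be locally bounded and $\omega$-psh. If $y$ or $u-u'$ has compact support, integration by parts gives
\begin{align}\label{PL}
\cE^\eta(u)-\cE^\eta(u')=\int y\,(\omega_u^2-\omega_{u'}^2)-\sum_ie_i\int_{E_i}(u-u')(\omega_u+\omega_{u'}).
\end{align}
In particular,
\begin{align}\label{cG}
\cG(u):=-\sum_i\int x_i(\omega_u^2-\omega^2)-\cE^\rho(u)=\sum_i\big(\cE^{\theta_i}(u)-\cE_i(u)\big)-\cE^\rho(u).
\end{align}

\subsection{The degeneration defined by a path}
Let $N$ be a path, and let $N^m$ be its piecewise linear interpolation at the points $s_j=j/m$, $0\le j\le m$. As $m\to\infty$, the integrals of $N^m$, $c_i(N^m)$ and $G(N^m)$ converge to those for $N$. With $f_N$ as in Lemma \ref{models}, let $g_t$ be a regularized maximum of the functions
\begin{align*}
\sum_in_i(s_j)x_i+f_{N(s_j)}-(1-s_j)t,\qquad0\le j\le m.
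\end{align*}
For large $t$, the function $g_t$ is smooth, nonpositive and $\omega$-psh. It is supported in a compact set $\cK$ independent of $t$ and $m$.

\begin{lemma}\label{slopes}
As $t\to\infty$,
\begin{align*}
\frac{\cE^\eta(g_t)}t\to-2\int_0^1[\eta]\cdot N^m\,ds,\qquad\frac{\cE_i(g_t)}t\to-2\int_0^1c_i(N^m)\,ds,\qquad\frac{\cG(g_t)}t\to2\cA(N^m).
\end{align*}
\end{lemma}

\begin{proof}
Put $\gamma(\xi)=\max_j\big(\sum_in_i(s_j)\xi_i-(1-s_j)\big)$ and $x=(x_1,\dots,x_k)$. The function $t\gamma(x/t)$ is $C\omega$-psh and within a bounded distance of $g_t$. So their difference has bounded Dirichlet energy, on $X$ and on each $E_i$, and we may compute with $t\gamma(x/t)$.

Let $\gamma_i$ be the restriction of $\gamma$ to the $i$th negative half-axis. Its slope jumps from $n_i(s_j)$ to $n_i(s_{j+1})$ at the point $-1/(m(n_i(s_{j+1})-n_i(s_j)))$. Summation by parts gives
\begin{align}\label{legendre}
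\int_{-\infty}^0\gamma_i'^2=\frac1m\sum_{j<m}\big(n_i(s_j)+n_i(s_{j+1})\big)=2\int_0^1n^m_i\,ds .
\end{align}
In $\cE^\eta$ the linear term is bounded. So are the terms containing $dx_i\wedge d^cx_l$ with $i\ne l$, because these forms are integrable. By dominated convergence, the term containing $dx_i\wedge d^cx_i$ equals $-t\,([\eta]\cdot E_i)\int\gamma_i'^2+o(t)$. This proves the first formula.

On $E_i$ only the levels $s_j\le s_*$ contribute, where $s_*$ is the last zero of $n_i^m$. The linear term of $\cE_i$ is $-2t(1-s_*)L\cdot E_i+o(t)$. As in \eqref{legendre}, a point of $E_i\cap E_l$ contributes $2t\int_0^{s_*}n_l^m+o(t)$ to the Dirichlet energy. This proves the second formula. The third follows from \eqref{G2} and \eqref{cG}, since $[\rho]=-K$.
\end{proof}

\subsection{Necessity of stability}

\begin{proposition}\label{necessary}
The class of a scalar-flat K\"ahler ALE metric is stable.
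\end{proposition}

\begin{proof}
Let $\omega$ be scalar-flat, let $N$ be a path not identically zero on $[0,1)$, and choose $\cK$ as above. The metric is real analytic. An elliptic operator with analytic coefficients on a connected noncompact manifold is surjective on smooth functions \cite{Mal}. So there is $f\in C_c^\infty(X)$ whose image under the linearized scalar curvature operator equals one near $\cK$. Replace $\omega$ by $\omega+\ve\,dd^cf$ with $\ve$ small. Now $S(\omega)\ge c>0$ on $\cK$, and by Lemma \ref{models} we may still take the $g_t$ to be supported in $\cK$.

Apply \eqref{tangent} with $\eta=0$ to $(1-\ve')g_t$, and let $\ve'\to0$. This gives
\begin{align*}
\cM(g_t)\ge-c\,\cE(g_t)\ge-\tfrac c3\,\cE^\omega(g_t).
\end{align*}
On the other hand $\omega_{g_t}\le C_m(\omega+\sum dx_i\wedge d^cx_i)$ uniformly in $t$, so $\omega_{g_t}^2\le C_me^{-\sum x_i}\omega^2$. Hence $\cM(g_t)\le\cG(g_t)+C_m$. By Lemma \ref{slopes}, $\cA(N^m)\ge\frac c3\int L\cdot N^m$. Letting $m\to\infty$ gives $\cA(N)>0$.
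\end{proof}

\subsection{An energy inequality for stable classes}

\begin{proposition}\label{local}
If $L$ is stable, every sufficiently small $\delta>0$ has the following property. Let $\Psi\le0$ be $\omega$-psh, compactly supported and locally bounded off $E$, and let $\ve>0$. Then
\begin{align*}
(1+\delta)\cE^\rho(u)\le\cH(u)+\ve\sup|u|+C_{\Psi,\ve}
\end{align*}
for all bounded $\omega$-psh functions $u$ with $\Psi\le u\le0$.
\end{proposition}

\begin{proof}
Let $\cM'=\cM+\delta_0\cE^\omega$, with $\delta_0$ from Lemma \ref{uniform}. Since $\rho\ge-C\omega$, we have $\cE^\rho(u)\le-C\cE^\omega(u)$ for $u\le0$. So it is enough to bound $\cM'(u)+\ve\sup|u|$ from below. We work on $\overline X$, and constants may now depend on $\Psi$.

Suppose that there is no lower bound. Since $\cM'(u)\ge-C\sup|u|$, there are $u^j$ with $T_j=\sup|u^j|\to\infty$ and $\cM'(u^j)\le-\ve T_j$. Parametrize the geodesic from $0$ to $u^j$ by $[0,T_j]$. By Lemma \ref{convex}, its point $u_t$ at time $t$ satisfies
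\begin{align}\label{ray}
\max(\Psi,-t)\le u_t\le0,\qquad\cM'(u_t)\le-\ve t,\qquad\cH(u_t)\le Ct .
\end{align}
Normalized potentials of bounded entropy form a compact set in the finite energy topology \cite[Theorem 2.17]{BBEGZ}. In that topology $\cM'$ is lower semicontinuous, and limits of geodesics are geodesics \cite{BDL}. So a subsequence converges to a geodesic ray $u_t$ satisfying \eqref{ray}.

By Kiselman's minimum principle, the functions
\begin{align*}
\hat u_s=\inf_{t\ge0}\big(u_t+(1-s)t\big),\qquad0\le s\le1,
\end{align*}
are $\omega$-psh. They are concave and decreasing in $s$, with $\hat u_0=0$ and $\hat u_s\ge\Psi$, and $u_t=\sup_s(\hat u_s-(1-s)t)$. Let $n_i(s)$ be the generic Lelong number of $\hat u_s$ along $E_i$. It is convex in $s$. By Siu's theorem the current $\omega+dd^c\hat u_s-\sum n_i(s)[E_i]$ is positive and has no mass on $E$. Its class therefore has nonnegative degree on each $E_i$. Thus $N(s)=\sum n_i(s)E_i$ is a path.

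Fix $m$, and form $g_t$ from this path. Let $w$ be the sum over $j$ of the quasi-psh functions $\hat u_{s_j}-\sum_in_i(s_j)x_i$, each normalized to be nonpositive, and put $w_t=\max(w,-t)$. Using $u_t\ge-t$ for the lower bound, we get
\begin{align}\label{sandwich}
g_t+w_t-C_m\le u_t\le g_t+t/m+C_m .
\end{align}
The function $w$ is finite off $E$, and $\Delta w$ has no mass on $E$. Dominated convergence gives $\int|\nabla w_t|^2=-\int w_t\Delta w=o(t)$. Also $\int|\nabla u_t|^2\le Ct$. The function $z_t=g_t+t/m+C_m-u_t$ is nonnegative and $-dd^cz_t\le\omega_{u_t}$. Therefore
\begin{align*}
\int dz_t\wedge d^cz_t\wedge\omega&\le\int\Big(\frac tm+2C_m-w_t\Big)\omega_{u_t}\wedge\omega\\
&\le\frac{Ct}m+O(1)+\|\nabla w_t\|_{L^2}\|\nabla u_t\|_{L^2}=\frac{Ct}m+o(t),
\end{align*}
with $C$ independent of $m$. It follows that $|\cE^\eta(u_t)-\cE^\eta(g_t)|\le C_\eta t/\sqrt m+o(t)$ for each $\eta$. Since $\cE_i$ is monotone, \eqref{sandwich} also gives $\cE_i(u_t)\le\cE_i(g_t)+Ct/m+O(1)$. Using Lemma \ref{slopes} and letting $m\to\infty$, we find
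\begin{align*}
\liminf_{t\to\infty}\frac{\cG(u_t)+\delta_0\cE^\omega(u_t)}t\ge2\cA(N)-2\delta_0\int_0^1L\cdot N\,ds\ge0 .
\end{align*}

Finally, $e^{-c\sum x_i}$ is locally integrable for each $c<1$, because $E$ has normal crossings. Hence $-c\sum\int x_i\,\omega_{u_t}^2\le\cH(u_t)+C_c$. As $\cH(u_t)\le Ct$, this shows $\cG(u_t)\le\cM(u_t)+o(t)$, and we have contradicted \eqref{ray}.
\end{proof}

\section{A priori estimates}\label{apriori}

In this section $\omega$ is normalized as in Lemma \ref{background}. We set up the continuity method, and bound the entropy along it when $L$ is stable.

\subsection{The continuity path}\label{path}
Fix a large integer $l$ and let $\cX=\{\vp\in L^4:\nabla\vp\in W^{l+3,2}\}$. For $\vp\in\cX$ with $\omega_\vp>0$, consider the system
\begin{align}\label{eq}
\omega_\vp^2=e^F\omega^2,\qquad\Delta_\vp(F-\lambda\vp)=s\tr_\vp\rho .
\end{align}
Equivalently $S(\omega_\vp)=\tr_\vp\eta-2\lambda$, where $\eta=(1-s)\rho+\lambda\omega$. Fix $\lambda_0$ with $\lambda_0\omega\pm\rho\ge\omega$. We first increase $s$ from $0$ to $1$ with $\lambda=\lambda_0$, and then decrease $\lambda$ towards $0$ with $s=1$. The initial solution is $\vp=0$. Solutions in $\cX$ are smooth, and tend to zero at infinity with all derivatives. They are the critical points of
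\begin{align}\label{functional}
\cH-s\cE^\rho+\lambda\cJ,\qquad\cJ(\vp)=\frac13\int d\vp\wedge d^c\vp\wedge(\omega+2\omega_\vp).
\end{align}

The gradient of \eqref{functional} is the sum of $-sS(\omega)\in L^{4/3}$ and the divergence of a $W^{l+1,2}$ vector field. It thus defines a smooth map into $W^{l,2}\cap\dot H^{-1}$, where $\dot H^{-1}$ is dual to the norm $\|\nabla f\|_{L^2}$. At a solution, the Hessian of \eqref{functional} is the usual sum of positive multiples of $\int|\bar\partial\nabla^{1,0}f|_\vp^2\,\omega_\vp^2$ and $\int\langle\eta,df\wedge d^cf\rangle_\vp\,\omega_\vp^2$, see \cite{Chen}. Since $\eta$ is uniformly positive, the Hessian dominates $\|\nabla f\|^2_{W^{1,2}}$. By the Lax-Milgram lemma and elliptic regularity, the linearization is an isomorphism. So the solutions form a smooth branch over a maximal relatively open initial segment of the path. They inherit all symmetries of $\omega$.

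On the first part of the path, the critical value of \eqref{functional} is concave in $s$, because the Hessian is positive. It vanishes at $s=0$ together with its derivative. On the second part its derivative in $\lambda$ is $\cJ\ge0$. So the critical value is nonpositive, and along the branch
\begin{align}\label{basic}
\cH(\vp)+\lambda\cJ(\vp)\le s\,\cE^\rho(\vp).
\end{align}

\subsection{The pointwise estimate}

\begin{proposition}\label{pointwise}
Let $\vp\in\cX$ solve \eqref{eq} with $0\le s\le1$ and $0<\lambda\le\lambda_0$, and let $Z=R^4\ge\max(1,\cH(\vp)+\lambda\cJ(\vp))$. There is a constant $c_0$ such that $f=\vp-c_0$ satisfies, for all $1\le a\le R^2$,
\begin{align}\label{C0}
-C_0\Big(\frac Za+a|\psi_a|+Rr\Big)\le f\le C_0(R^2+Rr),\qquad f\ge-C_0(Z+Rr).
\end{align}
Here $C_0$ depends only on the background. Moreover $F\le C_Z$, and $|\vp(p)-\vp(p')|\le C_Z\log(2+d(p,p'))$ for all $p,p'\in X$.
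\end{proposition}

\begin{proof}
\emph{Step 1: a weight.} Write $\vp=\vp_1+\vp_2$, where $\vp_1\le0$ decays and $\Delta\vp_1=(\Delta\vp-2)_+$. Since $\Delta\vp\ge-2$, we have $|\Delta\vp_2|\le2$. Lemma \ref{hessian} gives $\|\Delta\vp_1\|_{L^1}\lesssim Z$ and $\|\Delta\vp_2\|_{L^2}\lesssim R^2$. The Green's function is in weak $L^2$, so $\Vol\{\vp_1\le-R^2\}\lesssim Z$.

The Green potential of the restriction of $\Delta\vp_2$ to any ball $B(p,2\ell)$ is $O(R^2\log(2+\ell/R))$. By the Harnack inequality, the oscillation of $\vp_2$ on $B(p,\ell)$ is at most a quantity of this size plus a fixed fraction of its oscillation on $B(p,2\ell)$. As $\vp_2$ is bounded, iteration gives
\begin{align}\label{osc}
\osc_{B(p,\ell)}\vp_2\lesssim R^2\log(2+\ell/R).
\end{align}

If $\lambda R^2<1$, let $c_0$ be the value of $\vp_2$ at a fixed base point. Put $\varrho=C_1R^2+\ve_1R(R^2+r^2)^{1/2}$, with $\ve_1$ small and then $C_1$ large. If $\lambda R^2\ge1$, then $\cJ(\vp)\le R^6$ and $\|\vp\|_{L^4}\lesssim R^3$. Hence $\Vol\{|\vp|\ge R^2\}\lesssim Z$, and $\vp\lesssim R^2$ by the mean value inequality. In this case put $c_0=0$ and $\varrho=C_1R^2$. In both cases the set $\{f\le-\varrho\}$ is compact, and
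\begin{align}\label{weight}
f\le\varrho\lesssim R^2+Rr,\qquad\pm dd^c\varrho\le\tfrac14\omega,\qquad\Vol\{f\le-\varrho\}\lesssim Z .
\end{align}
Moreover, either $\varrho=C_1R^2$ or $\lambda\le1/a$.

\emph{Step 2: the density.} Set $\Theta=\psi_a-\varrho/a\le0$, so that $dd^c\Theta\ge\beta-C\omega/a$. With $A$ as after \eqref{psi}, define
\begin{align*}
\mu=\lambda+\Lambda/a,\qquad U=F-\mu(f+\varrho)+(A+1)\Theta,\qquad U_0=\max(1,\sup U).
\end{align*}
By \eqref{eq} and \eqref{weight}, $a\Delta_\vp(U-\Theta)\ge(\frac34\Lambda-C)\tr_\vp\omega-2\Lambda$ off $E$, with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that
\begin{align}\label{subsol}
a\Delta_\vp(U-\Theta)\ge3\tr_\vp\omega-2\Lambda,\qquad(A+1)\mu^{-1}dd^c\Theta\ge-\tfrac14\omega .
\end{align}
We claim that
\begin{align}\label{U0}
U_0\lesssim Z/a^2+\mu R^2 .
\end{align}
Put $Q=C_2(U_0+\mu R^2+Z/a^2)$, with $C_2$ large. By \eqref{weight} and the sentence following it,
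\begin{align}\label{density}
F\le Q/2+C|\Theta| .
\end{align}

The compact set $\Omega=\{F\ge1\}\cup\{f\le-\varrho\}$ is the union of $\Omega_0=\Omega\cap\{F\le2\}$ and finitely many sets $\Omega_j=\{2^j\le F\le2^{j+1}\}$, $j\ge1$. We have $\int_{\Omega_j}e^F\lesssim2^{-j}Z$. Choose $0\le g_j\in C_c^\infty(X)$ with
\begin{align*}
g_j\ge4^{j+1}\Lambda^2e^F\text{ on }\Omega_j,\qquad g_j\le\exp(C2^j),\qquad\int g_j\lesssim2^jZ .
\end{align*}
Let $w_j$ be $2^{-j-1}$ times the solution of Lemma \ref{MA} for $g_j$. Then $-C2^{j/2}R^2\le w_j\le0$. The form $2^{-j-1}\omega+dd^cw_j$ is positive, and its trace with respect to $\omega_\vp$ is at least $2\Lambda$ on $\Omega_j$.

If $2^j\ge Q$, then $|\Theta|\gtrsim2^j$ on $\Omega_j$ by \eqref{density}. For these $j$ replace $w_j$ by $\max(w_j,a_j\Theta)$, where $a_j=C2^{-j/2}R^2$ is large enough that nothing changes near $\Omega_j$. We have $\sum a_j\lesssim R^2/\sqrt Q\le a/\sqrt{C_2}$. So if $C_2$ is large, the sum $w=\sum w_j$ satisfies
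\begin{align*}
a\Theta-CR^2\sqrt Q\le w\le0,\qquad\Delta_\vp w\ge2\Lambda-2\tr_\vp\omega\quad\text{on }\Omega\setminus E .
\end{align*}
At each point, the last inequality holds for a smooth function touching $w$ from below, obtained by selecting the larger entry of each maximum.

The function $U-\Theta+w/a$ is at most $1$ outside $\Omega$, and tends to $-\infty$ along $E$. By \eqref{subsol} it has no local maximum in $\Omega\setminus E$. It is therefore at most $1$ everywhere. Thus $U_0\le1+CR^2\sqrt Q/a$, which implies \eqref{U0}.

\emph{Step 3: the potential.} The function
\begin{align*}
f+\varrho-(A+1)\mu^{-1}\Theta=\mu^{-1}(F-U)
\end{align*}
is positive near $E$ and near infinity. At a negative minimum, \eqref{weight} and \eqref{subsol} give $\omega_\vp\ge\omega/2$, so $F\ge-2$ there. The function is therefore at least $-(2+U_0)/\mu$ everywhere. Since $\mu^{-1}\le a$ and $R^2\le Z/a$, \eqref{U0} gives the first estimate in \eqref{C0}.

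When $a=1$, the inequality $dd^c\Theta\ge\beta-C\omega$ remains true with $\psi_1$ replaced by zero. The same proof then applies on all of $X$, and gives the second estimate in \eqref{C0}.

For the last assertions fix $p\in X$, again take $a=1$ and omit $\psi_1$, and let constants depend on $Z$. If $\lambda R^2<1$, use $c_0=\vp_2(p)$ and $\varrho=C_Z+\ve_1r_p$, where $r_p$ is a smoothing of $1+d(p,\cdot)$ with uniformly bounded derivatives. This weight has the properties used in Steps 2 and 3, by \eqref{osc}. We obtain $F(p)\le C_Z$ and $|\vp_1(p)|\le C_Z$, and \eqref{osc} finishes the proof. If $\lambda R^2\ge1$, the constant weight bounds $\sup F$ and $\sup|\vp|$ directly.
\end{proof}

\subsection{The entropy bound}

\begin{proposition}\label{entropy}
If $L$ is stable, then $\cH+\lambda\cJ$ is bounded along the branch of solutions.
\end{proposition}

\begin{proof}
Suppose that $Z=R^4=\cH(\vp)+\lambda\cJ(\vp)\to\infty$ along a sequence of solutions, and let $f$ be as in Proposition \ref{pointwise}. We have $\int\rho\wedge(\omega+\omega_\vp)=0$ by Lemma \ref{background}, so \eqref{basic} gives
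\begin{align}\label{Zle}
Z\le\cE^\rho(f).
\end{align}
Put $\Pi=1+|\psi_{R^2}|$. At a point where $\Pi\le Z$, use \eqref{C0} with $a=R^2/\sqrt\Pi$. At other points use its second inequality. We obtain
\begin{align}\label{sqrt}
-CR^2\sqrt\Pi\le f\le CR^2\quad\text{and}\quad f\ge-CZ\qquad\text{on }\{r\le4R\}.
\end{align}

The form $\rho+\sum d_i\theta_i$ is $dd^c$-exact near $E$. Hence there is a compactly supported function $y$, with $y-\sum d_ix_i$ smooth, such that
\begin{align*}
dd^cy=\kappa+\sum d_i[E_i],\qquad\rho=\kappa+\rho',
\end{align*}
and $\rho'$ vanishes on a fixed neighborhood $\mathcal V$ of $E$. Fix $0<\ve<\min(\frac14,\tau-1)$. Then fix $0<\delta\le\ve/A$ so small that Proposition \ref{local} applies and $(1+\delta)d_i>-1$ for all $i$. We estimate $\cE^\kappa(f)$ and $\cE^{\rho'}(f)$ separately.

\emph{Step 1: the part closest to $E$.} Fix $a\ge1$, and let $R$ be large depending on $a$. Put $f_a=f+2C_0Z/a$. By \eqref{C0},
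\begin{align*}
f_a\ge C_0a\psi_a+C_0Z/(2a)\qquad\text{on }\{r\le R\}.
\end{align*}
So within this region $\{f_a\le0\}\subset\{\psi<-R\}$. Choose $a'\ge a$, independent of $R$, such that $\Psi=C_0a\psi_{a'}$ is $\omega$-psh. Extend $\omega$ from a neighborhood of the support of $\Psi$ to $\overline X$. Let $u_1$ be the largest $\omega$-psh function on $\overline X$ which is nonpositive, and at most $f_a$ on $\{r\le R\}$. Then $\max(\Psi,-CZ)\le u_1\le0$.

The obstacle is the minimum of two smooth functions, so $u_1$ has bounded Laplacian \cite{DR}. Its Monge-Amp\`ere measure is carried by the contact set, where it agrees with that of the obstacle. Thus $\omega_{u_1}^2=\omega_\vp^2$ on the set
\begin{align*}
\cU_1=\{u_1=f_a<0,\ r\le R\}\subset\{\psi<-R\},
\end{align*}
and $\omega_{u_1}^2\le\omega^2$ elsewhere. In particular $\cH(u_1)\le\int_{\cU_1}h(e^F)+C_a$. Also $|\cE^{\rho'}(u_1)|\le C_a$, since $\Psi$ is bounded outside $\mathcal V$. Proposition \ref{local}, with error term $a^{-1}\sup|u_1|$, gives
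\begin{align*}
(1+\delta)\cE^\kappa(u_1)\le\int_{\cU_1}h(e^F)+CZ/a+C_a .
\end{align*}

For large $C$, the function equal to $\max(f-CR^2,\Psi)$ on $\{\psi\le0\}$ and to $\Psi$ elsewhere is a competitor for $u_1$. Hence $f-CR^2\le u_1\le f_a$ on $E$, and $|f-u_1|\lesssim Z/a$ there. Applying \eqref{PL} to $f$ and $u_1$, we conclude that
\begin{align}\label{near}
\cE^\kappa(f)\le\frac1{1+\delta}\int_{\cU_1}h(e^F)+\int_{X\setminus\cU_1}ye^F+\frac{CZ}a+C_a .
\end{align}

\emph{Step 2: a comparison metric.} Let $\alpha=1-\ve/2$ and $c=\alpha^{-2}(4R)^\ve$, and set
\begin{align*}
q=c\,r^{2\alpha}-r^2,\qquad\ho=\omega+dd^cq .
\end{align*}
On $\{r\le4R\}$ the function $q$ is convex and increasing in $\log r$. So there $\omega\le\ho\lesssim c\,\omega$ and $0\le q\lesssim R^2$. For $r\ge r_0$, with $r_0$ independent of $R$, the form $\ho$ is a multiple of the cone metric $i\partial\bar\partial|z|^{2\alpha}$ up to a relative error in $C^\infty_{\ve-\tau}$, bounded uniformly in $R$. In particular $\ho$ is an asymptotically conical K\"ahler form, comparable to $(R/r)^\ve\omega$ for $r\ge r_0$. Functionals based at $\ho$ will carry a hat.

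Let $\cU_2=\{\psi\ge-R,\ r\le R\}$, which is disjoint from $\cU_1$. Choose a smooth function $\nu$, supported in $\{\psi>-R-1,\ r<2R\}$, with $(e^F-1)_+\mathbf 1_{\cU_2}\le\nu\le e^F$. Take it so close to its lower bound that
\begin{align}\label{nu}
\int h(1+\nu)\le\int_{\cU_2}h(e^F)+1,\qquad\int y\nu=\int_{\cU_2}ye^F+O(1).
\end{align}
The bound $\cH(\vp)\le Z$ gives $\int\nu\lesssim Z$, and $\int_{r\le\ell}\nu=o(Z)$ for each fixed $\ell$. By Section \ref{MAsec} there is $u\le0$ with
\begin{align*}
(\ho+dd^cu)^2=\ho^2+\nu\,\omega^2,\qquad u=O(r^{-2\alpha+\ve'})\text{ for all }\ve'>0 .
\end{align*}
Since $\ho\ge\omega$ on the support of $\nu$, convexity of $h$ gives $\widehat\cH(u)\le\int h(1+\nu)$. We claim that
\begin{align}\label{compare}
\sup|u|\lesssim R^{5/2},\qquad|u-f|\lesssim R^2\quad\text{on }\{r\le R\}\setminus\mathcal V .
\end{align}

For the lower bound on $u$, let $u'=f+C(r^2+\psi-\log R^2)$, with $C$ so large that $\ho+dd^cu'\ge\ho+\omega_\vp$. Then $u'$ is a subsolution of the equation for $u$, and $|u'|\lesssim R^2$ on $\{2R\le r\le4R\}$. Let $\Psi'=A_1R^2\psi_{A_2R^2}$, where $A_1$ and then $A_2$ are large constants. This function is $\ho$-psh: it fails to be psh only where $r^2$ is comparable to $A_2R^2$, and there $dd^c\Psi'\ge-C(A_1/A_2)\omega$ while $\ho\gtrsim A_2^{-\ve/2}\omega$. It increases by at least $A_1R^2$ between $r=2R$ and $r=4R$. After subtracting a constant of size $O(R^2)$ from $u'$, we therefore have $u'>\Psi'$ on $\{r=2R\}$ and $u'<\Psi'$ on $\{r=4R\}$. Gluing by a maximum gives a subsolution which equals $u'$ on $\{r\le2R\}$ and vanishes near infinity. Hence
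\begin{align*}
u\ge f+C\psi-CR^2\qquad\text{on }\{r\le2R\}.
\end{align*}
By \eqref{sqrt}, $u\ge-CR^{5/2}$ on the support of $\nu$. The minimum principle extends this to $X$.

For the upper bound, note that $\omega_{q+u}^2\ge\omega_\vp^2$ on $\cU_2$. By \eqref{sqrt},
\begin{align*}
q+u+CR^{3/2}(\psi-\log R^2)-CR^2\le f
\end{align*}
on the boundary of $\cU_2$. The comparison principle gives the same inequality on $\cU_2$. This proves \eqref{compare}.

\emph{Step 3: convexity at infinity.} The form $\eta=\ve\beta-\delta\rho$ is semipositive. Put
\begin{align*}
W=\log(\ho^2/\omega^2)+\ve\psi-\log(c^2\alpha^3).
\end{align*}
Off $E$ we have $\Ric(\ho)-\eta=(1+\delta)\rho-dd^cW$. The cone metric has volume density $c^2\alpha^3r^{-2\ve}$, so the logarithms in $W$ cancel at infinity. Thus $W-\ve r^{-1/2}$ is bounded in $C^\infty_{-1}$ on $\{r\ge r_0\}$, uniformly in $R$, and $W\le Cr^{-1/2}$ on $X$.

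On the cone, $r^{-1/2}$ is a multiple of the radius to the power $-1/(2\alpha)\in(-2,0)$, so it is strictly superharmonic. After increasing $r_0$, it follows that $(\Ric(\ho)-\eta)\wedge\ho$ is positive for $r\ge r_0$. On $\{r\le r_0\}$ it is $O(c^3)$, because there $\ho\ge\omega$ and the derivatives of $\ho$ are $O(c)$. Apply \eqref{tangent}, based at $\ho$, to cutoffs of $u$, and send the cutoff radius to infinity. The form $\Ric(\ho)-\eta$ is $O(r^{-5/2})$, so the decay of $u$ justifies the limit. We get
\begin{align*}
\widehat\cH(u)-\widehat\cE^{\,\Ric(\ho)-\eta}(u)\ge-Cc^3\sup|u|\ge-CR^{13/4}.
\end{align*}
The same decay justifies \eqref{PL} for the function $W$. The terms on the $E_i$ are $O(\sup|u|)$, and so
\begin{align*}
(1+\delta)\widehat\cE^\rho(u)\le\widehat\cH(u)+\int W\nu+o(Z).
\end{align*}
Here $\int W\nu\lesssim\int r^{-1/2}\nu=o(Z)$. Formula \eqref{PL} also gives $\widehat\cE^\kappa(u)=\int y\nu+o(Z)$. With \eqref{nu}, this yields
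\begin{align}\label{far}
\widehat\cE^{\rho'}(u)\le\frac1{1+\delta}\int_{\cU_2}h(e^F)-\int_{\cU_2}ye^F+o(Z).
\end{align}

\emph{Step 4: comparison of the energies.} Integration by parts gives
\begin{align}\label{three}
\begin{split}
\cE^{\rho'}(f)-\widehat\cE^{\rho'}(u)={}&2\int(f-u)\rho'\wedge\omega+2\int du\wedge d^cq\wedge\rho'\\
&+\int(f-u)\,dd^c(f+u)\wedge\rho' .
\end{split}
\end{align}
We show that each term is $o(Z)$. On the support of $\rho'$ we have $|f-u|\lesssim R^2$ for $r\le R$, and $|f-u|\lesssim Rr+R^{5/2}$ for $r\ge R$. Since $\rho'\wedge\omega=O(r^{-6})$, the first term is $O(R^2)$.

For the second term, note that
\begin{align*}
\int r^{-\ve}|\nabla u|^2\lesssim\int du\wedge d^cu\wedge\ho\le\int|u|\nu\lesssim R^{13/2}.
\end{align*}
Also $|\nabla q||\rho'|\lesssim c\,r^{-1-\tau}$, and $r^{\ve-2-2\tau}$ is integrable. By the Cauchy-Schwarz inequality, the second term is $O(cR^{13/4})=O(R^{7/2})$.

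For the third term, put
\begin{align*}
I(\ell)=\ell^{-2}\int_{\ell\le r\le2\ell}\big(|dd^cf|+|dd^cu|\big),\qquad\ell\ge1 .
\end{align*}
Apply Lemma \ref{hessian} to $(\omega,\vp)$ and to $(\ho,u)$. For $\ell\ge R$ it gives $I(\ell)\lesssim\ell^{-2}(\ell/R)^\ve Z+\sqrt Z\lesssim R^2$. Next, $dd^cf$ and $dd^cu$ are differences of the positive forms $\omega$, $\omega_f$, $\omega_q$, $\omega_{q+u}$. Applying \eqref{m1} to these forms with $\ell'=R$ extends the bound $I(\ell)\lesssim R^2$ to all $\ell$. By \eqref{sqrt} and \eqref{compare}, their potentials are $O(R^2\sqrt{\log R})$ on $\{R^{1/2}\le r\le R\}$. So \eqref{m2} and \eqref{m1} give $I(\ell)\lesssim R^2/\sqrt{\log R}$ for $\ell\le R^{1/2}/4$. Summing over dyadic $\ell$, and using $|\rho'|\lesssim r^{-2-\tau}$, we bound the third term by
\begin{align*}
C\Big(\frac{R^4}{\sqrt{\log R}}+R^{4-\tau/2}+R^{9/2-\tau}\Big)=o(Z).
\end{align*}

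\emph{Step 5: conclusion.} Let $\cU_3=X\setminus(\cU_1\cup\cU_2)$. The function $e^{(1+\delta)y}-1$ is integrable, since $(1+\delta)d_i>-1$. Hence $(1+\delta)\int_{\cU_3}ye^F\le\int_{\cU_3}h(e^F)+C$. Combining this with \eqref{Zle}, \eqref{near}, \eqref{far} and \eqref{three}, we find
\begin{align*}
Z\le\cE^\kappa(f)+\cE^{\rho'}(f)\le\frac{\cH(\vp)}{1+\delta}+\frac{CZ}a+o(Z).
\end{align*}
Here $\cH(\vp)\le Z$, and $C$ and $\delta$ do not depend on $a$. For large $a$ this is a contradiction.
\end{proof}

\section{Scalar-flat K\"ahler ALE metrics in stable classes}\label{exist}

We now pass from the entropy bound to smooth estimates, and then let $\lambda$ tend to zero.

\subsection{Higher order estimates}
The following is a localized form of the estimates of Chen-Cheng \cite{CC}.

\begin{proposition}\label{higher}
For solutions as in Proposition \ref{pointwise}, the forms $\omega_\vp$ and $\omega$ are uniformly equivalent, and all derivatives of $\omega_\vp$ are bounded, in terms of $Z$ alone.
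\end{proposition}

\begin{proof}
Constants may depend on $Z$. Fix $p\in X$ and put $\tilde\vp=\vp-\vp(p)+\ve_1r_p$, with $r_p$ as in the proof of Proposition \ref{pointwise}. That proposition shows that $\tilde\vp$ is bounded on $B(p,1)$ and that $\tilde\vp\ge\frac12\ve_1r_p-C$. For large $\Lambda$, \eqref{eq} gives
\begin{align}\label{super}
\Delta_\vp(F+\Lambda\tilde\vp)\le-\tfrac12\Lambda\tr_\vp\omega+C\Lambda .
\end{align}
At a minimum of $F+\Lambda\tilde\vp$ this bounds $\tr_\vp\omega$ from above, and hence $F$ from below. It follows that $F(p)\ge-C$. As $p$ is arbitrary, $F$ is bounded. So $T=\tr\omega_\vp$ is bounded below, and comparable to $\tr_\vp\omega$.

The Aubin-Yau inequality reads $\Delta_\vp\log T\ge\Delta F/T-CT$. For $n\ge2$ and large $\Lambda$, set
\begin{align*}
V=T^ne^{-n(n+1)(F+\Lambda\tilde\vp)},\qquad W=nF+(n+1)\Lambda\tilde\vp .
\end{align*}
By \eqref{super}, $\Delta_\vp\log V\ge\Delta W/T+T-C_n$. Moreover $\log(Ve^F/T)=(1-\frac1n)\log V-W$. Since $V$ decays exponentially, we may integrate by parts:
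\begin{align*}
\int\frac{Ve^F}T\Delta W=\int\frac{Ve^F}T\Big(|\nabla W|^2-\big(1-\tfrac1n\big)\langle\nabla\log V,\nabla W\rangle\Big)\ge-\int V|\nabla\log V|^2_\vp\,\omega_\vp^2 .
\end{align*}
The identity $\int\Delta_\vp V\,\omega_\vp^2=0$ now gives $\int VT\le C_n\int V$. Separating the set where $T\le2C_n$, we see that $\int V$ is bounded. So $T$ is bounded in $L^n(B(p,1))$ for every $n$.

As in \cite{CC}, the Bochner formula and $\Ric(\omega_\vp)=\rho-dd^cF$ give
\begin{align*}
e^{-F/2}\Delta_\vp\big(e^{F/2}|\nabla F|_\vp^2\big)\ge|dd^cF|_\vp^2-CT|\nabla F|_\vp^2-2|\nabla\Delta_\vp F|_\vp|\nabla F|_\vp .
\end{align*}
By \eqref{eq}, $|\nabla\Delta_\vp F|_\vp\le CT^3(1+|\nabla\omega_\vp|)$. Also $\Delta_\vp T\ge C^{-1}T^{-2}|\nabla\omega_\vp|^2+\Delta F-CT^2$. Hence $\Xi=e^{F/2}|\nabla F|_\vp^2+T$ satisfies $\Delta_\vp\Xi\ge-CT^8\,\Xi$. Testing \eqref{eq} against a cutoff of $F$ bounds $\Xi$ in $L^1(B(p,\frac12))$. The ellipticity ratio of $\Delta_\vp$ and the potential $T^8$ are bounded in every $L^n$, so local Moser iteration \cite{Tru} bounds $\Xi(p)$.

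Thus the metrics are uniformly equivalent, and $F$ is uniformly Lipschitz. For a potential with bounded Laplacian and positive H\"older Monge-Amp\`ere density there is an interior $C^{2,\gamma}$ estimate \cite{Wang}. Schauder theory for \eqref{eq} does the rest.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Clearly (1) implies (2), and (2) implies (3) by Proposition \ref{necessary}. Assume (3), and normalize $\omega$ by Lemma \ref{background}. By Proposition \ref{entropy}, the estimates of Proposition \ref{higher} hold uniformly along the branch. By Lemma \ref{hessian}, $F$ and $dd^c\vp$ are bounded in $L^2$.

While $\lambda$ stays away from zero, $\nabla\vp$ is bounded in $L^2$ too. The $L^2$ elliptic estimates for
\begin{align}\label{linear}
(\omega+\omega_\vp)\wedge dd^c\vp=(e^F-1)\omega^2,\qquad\Delta_\vp F=\lambda\Delta_\vp\vp+s\tr_\vp\rho
\end{align}
then bound $\vp$ in $\cX$. The inverse of the linearization is bounded as well. So the branch is Lipschitz in the parameter, and cannot end at a positive value of $\lambda$.

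Let $\lambda\to0$. After subtracting constants, a subsequence converges smoothly on compact sets to a function $\vp=O(\log(2+r))$ such that $\omega_\vp$ is scalar-flat K\"ahler. It has the required symmetries. In the limit, $F$ and $dd^c\vp$ are in $L^2$ and have bounded derivatives, so they tend to zero at infinity.

Since $\tau<2$, we have $\Delta_\vp r^{-\tau}\le-C^{-1}r^{-2-\tau}$ near infinity, while $\Delta_\vp F=O(r^{-2-\tau})$. The maximum principle gives $F=O(r^{-\tau})$. Now rescale the dyadic annuli to unit size. The coefficients of $\Delta_\vp$ become uniformly close to constants, so the $W^{2,p}$ estimates bound the rescaled $C^{1,\gamma}$ norm of $F$ by $Cr^{-\tau}$. By \cite{Wang} the rescaled metrics are uniformly H\"older. Schauder estimates for \eqref{linear}, with $\lambda=0$, give $\vp\in C^\infty_{2-\tau}$. This proves (1). \qed

\section{The cone of stable classes}\label{stable}

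It remains to compute with the function $G$. The arguments here, like that of Lemma \ref{uniform}, use only the first item in Section \ref{surface}. They therefore apply to every resolution of $Y$. Recall from Lemma \ref{models} that all positive areas occur on $X$.

\subsection{Proof of Theorem \ref{t2}}
We begin with (2). Let $N\ne0$ be admissible and $P=L-N$. Then
\begin{align}\label{GD}
G(N)=-(K+D)\cdot N+\sum_{n_i>0}\big(\gamma_iL+(1-\gamma_i)P\big)\cdot E_i+\sum_{n_i=0}\gamma_i\,N\cdot E_i .
\end{align}
If all $\gamma_i\le1$, every term is nonnegative. Since $N^2<0$, some $i$ has $n_i>0$ and $P\cdot E_i>L\cdot E_i$, and its term is positive. So every class is stable.

Suppose instead that $\gamma_j>1$. Let $I=\{i:\gamma_i>0\}$. By minimality of $D$, we have $(K+D)\cdot E_i=0$ for $i\in I$. Let $N_0$ be the combination of the curves indexed by $I$ with $N_0\cdot E_i=-\delta_{ij}$ for $i\in I$. It is effective and contains $E_j$, by negative definiteness. Give $E_i$ the area $\ve$ if $i\in I$, and $1+N_0\cdot E_i$ otherwise. Then $sN_0$ is a path, and \eqref{GD} gives $G(sN_0)=(1-\gamma_j)s+O(\ve)$. For small $\ve$ the class is not stable. By Theorem \ref{t1}, this proves (2).

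On the minimal resolution of $Y$ we have $K\cdot E_i\ge0$. So $-1<d_i\le0$ and $\gamma_i\le-d_i<1$, and every class is stable. To prove (1), it is therefore enough to show that a stable class $L$ gives a stable class $L'=\pi^*L-\ve E_0$ on the blow-up $\pi$ of any point, where $E_0$ is the new curve and $\ve$ is small. This is the numerical counterpart of the gluing theorem of Arezzo-Pacard \cite{AP}.

Let $N'$ be admissible for $L'$, and put $e=(L'-N')\cdot E_0\ge0$. Then $N=\pi_*N'$ is admissible for $L$, and $L'-N'=\pi^*(L-N)-eE_0$. Let $\mu\le2$ be the multiplicity of $B_N$ at the point. Let $\iota=1$ if $N'$ contains $E_0$, and $\iota=0$ otherwise. Writing $G(N)=(K+B_N)\cdot(L-N)-K\cdot L$, we find
\begin{align*}
G(N')=G(N)+(1+\iota-\mu)e-\ve .
\end{align*}
If $\iota=0$ then $e\le\ve$. So $G(N')\ge G(N)-2\ve$ in all cases. If $N=0$ and $N'\ne0$, then $G(N')=2e-\ve\ge\ve$. The push-forward of a path is a path, so Lemma \ref{uniform} shows that $L'$ is stable once $2\ve<\delta_0$. \qed

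\subsection{Proof of Proposition \ref{star}}
Admissible divisors form a convex polyhedron which contains $0$, is closed under coefficientwise minima, and is unbounded in each coefficient. So $N_t$ exists, and is convex and piecewise linear in $t$. The paths $N_{sT}$ show that the condition is necessary.

Let $v_i$ be the number of curves meeting $E_i$. By \eqref{G2},
\begin{align*}
G(N)=\sum_ic_i(N)+\sum_i(2-v_i)n_i .
\end{align*}
Each $c_i$ is nondecreasing on admissible divisors, and $v_i\le2$ for $i\ne1$. Hence $G(N)\ge G(N_{n_1})$, and $G(N)>0$ if $N\ne0$ and $n_1=0$. Now consider a path on which $n_1$ does not vanish identically on $[0,1)$, and let $s(t)$ be the inverse of $n_1(s)$ for $t>0$. Then $\cA(N)\ge\int G(N_t)s'(t)\,dt$. The function $s'$ is positive and nonincreasing, so this integral is a positive superposition of the integrals $\int_0^TG(N_t)\,dt$. This proves sufficiency. \qed

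In Example \ref{ex}, the three generations of curves have self-intersection $-1-m$, $-2$ and $-1$. The coefficients of $D$ on them are $2(m-1)/(m+2)$, $(m-1)/(m+2)$ and $0$. These are at most one exactly when $m\le4$. With the stated areas,
\begin{align*}
G(N_t)=a+2t-\tfrac m2\min\big((t-b)_+,2c\big),\qquad t>0.
\end{align*}
The integral of this function over $[0,T]$ is at most $T^2-(mc-a)T+mc(b+c)$, with equality for $T\ge b+2c$. The integral is increasing on $[0,b]$, and increasing or concave on $[b,b+2c]$. So it is positive for all $T>0$ if and only if this quadratic has no positive root, which is the inequality claimed.

\end{document}
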